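# Integral Hasse principle in pencils of affine conics and Selmer groups of real quadratic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study integer solutions of $f(t)x^2-g(t)y^2=1$, where $fg$ is a product of two linear polynomials. Under an explicit genericity condition, we show that two Brauer classes give the only obstruction to solutions with $t$ large and $f(t)g(t)$ squarefree. Earlier results for such pencils over the affine line assume Schinzel's hypothesis, which here is a twin prime conjecture. As an application, we obtain a local-global principle for the negative Pell equation $x^2-(at+b)(ct+d)y^2=-1$. The proof constructs fibres with minimal Selmer group without asking either linear polynomial to take prime values.

## 1. Introduction

### 1.1. Selmer groups along a quadratic polynomial

For a squarefree integer $D>1$, let $\operatorname{Sel}(D)\subset\mathbb Q^\times/\mathbb Q^{\times2}$ consist of the squarefree integers, of either sign, that divide the discriminant of $\mathbb Q(\sqrt D)$ and are norms from that field. Harpaz [Ha] adapted Swinnerton-Dyer's descent-fibration method [SD] to Selmer groups of this kind, and so found integral points on pencils of affine conics over $\mathbb P^1$. His results are unconditional because a point of $\mathbb P^1(\mathbb Q)$ has two integer coordinates, so that the Green–Tao–Ziegler theorem [GTZ] supplies the necessary primes. The recent prime value theorem of Achenjang and Woo [AW] also needs two variables.

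Over the affine line there is only one variable. Uppal [Up] carried out the method in that setting, assuming Schinzel's hypothesis. Dirichlet's theorem handles one degenerate fibre, but two already lead to a twin prime problem. We show how to do without Schinzel's hypothesis in this case.

Throughout, $f,g\in\mathbb Z[t]$ satisfy
$$D:=fg=\kappa\,\ell_1\ell_2,\qquad \ell_i=a_it+b_i,$$
where $\kappa,a_1,a_2$ are positive integers, $\gcd(a_i,b_i)=1$, and $\Delta:=a_1b_2-a_2b_1\ne0$. Put
$$A=\kappa a_1a_2,\qquad \theta_i=-b_i/a_i,\qquad \lambda_i=f(\theta_i)-g(\theta_i)\in\mathbb Q^\times .$$
Let $\mathcal U$ be the affine scheme
$$f(t)x^2-g(t)y^2=1 .$$
Its fibre over $\theta_i$ is a pair of parallel lines defined over $\mathbb Q(\sqrt{\lambda_i})$.

**Condition 1.1.** None of $A$, $\pm A\lambda_1$, $\pm A\lambda_2$ is a square. If $f$ or $g$ is constant, then $\lambda_1=\lambda_2$ is not a sum of two squares.

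Call $(x_p,y_p,t_p)_p\in\prod_p\mathcal U(\mathbb Z_p)$ *admissible* if $p^2\nmid D(t_p)$ for all $p$, and
$$\prod_p\,(\ell_i(t_p),\lambda_i)_p=1\qquad(i=1,2).\tag{1.1}$$
The factors with $p\nmid 2A\Delta$ are trivial, since for these $p\mid\ell_i(t_p)$ forces $\lambda_i$ to be a square modulo $p$. Equation (1.1) is the Brauer–Manin condition for the quaternion algebras $(\ell_i(t),\lambda_i)$, with $t$ large at the real place. Section 5 establishes the following.

**Theorem 1.2.** *Assume Condition 1.1, let $(x_p,y_p,t_p)_p$ be admissible, and let $S_0$ be a finite set of primes. There are infinitely many positive integers $t$, as close as we please to $t_p$ for all $p\in S_0$, such that $D(t)$ is squarefree and*
$$\operatorname{Sel}(D(t))=\{1,\ f(t),\ -g(t),\ -D(t)\}.$$

### 1.2. Hasse principle for pencils of affine conics

From Theorem 1.2 we deduce, in Section 6, an unconditional local-global principle.

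**Theorem 1.3.** *Assume Condition 1.1. Let $\mathcal U(\mathbb Z)^+$ be the set of integral points at which $\ell_1(t),\ell_2(t)>0$ and $D(t)$ is squarefree. The following are equivalent:*

1. *there is an admissible point of $\prod_p\mathcal U(\mathbb Z_p)$;*
2. *$\mathcal U(\mathbb Z)^+$ is non-empty;*
3. *$\mathcal U(\mathbb Z)^+$ is Zariski dense in $\mathcal U_{\mathbb Q}$.*

We do not treat pencils with more than two degenerate fibres. With $r$ of them, merely finding a locally soluble fibre includes the $r$-tuples conjecture for sums of two squares, which is open in general.

### 1.3. Hasse principle for the negative Pell equation

Fouvry and Klüners [FK] found the order of magnitude of the number of squarefree $D\le X$ for which $x^2-Dy^2=-1$ is soluble, and Koymans and Pagano [KP] found the asymptotic. The values of a quadratic polynomial are too sparse for these results to apply. In Section 7 we prove the following.

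**Corollary 1.4.** *Let $a,b,c,d$ be integers with $a,c>0$ and $\gcd(a,b)=\gcd(c,d)=1$, and suppose that $ac$ is not a square. For the equation*
$$x^2-(at+b)(ct+d)\,y^2=-1,$$
*the following are equivalent:*

1. *it has an integer solution with $at+b>0$;*
2. *it has integer solutions for infinitely many positive integers $t$;*
3. *for some integer $t$, each of $at+b$ and $ct+d$ is congruent to $1$, $2$ or $5$ modulo $8$, and they are not both even.*

The hypothesis on $ac$ cannot be dropped. Indeed, $t(t+1)$ satisfies (3), but $\sqrt{t(t+1)}$ has a continued fraction of period $2$ for every $t>1$.

### 1.4. Strategy of proof of Theorem 1.2

The Selmer group is the kernel of the Rédei matrix, whose entries are residue symbols between the primes dividing $D(t)$. Following Swinnerton-Dyer and Harpaz, we first find a congruence class of $t$ for which this kernel would be minimal if $\ell_1(t)$ and $\ell_2(t)$ were prime up to fixed factors (Proposition 2.2).

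A sieve gives instead $h+2$ large prime factors, with $h$ bounded but unknown, and says nothing about the symbols between them. Lemma 2.3 makes those symbols irrelevant. It applies when auxiliary small prime factors contribute a kernel of dimension exactly $h$, and this kernel pairs perfectly with $h$ of the large primes. The criterion is similar in spirit to the rank-lowering argument of Mazur and Rubin [MR].

The difficulty is that the auxiliary primes must be fixed before $h$ is known. We therefore make the same large primes occur in many fibres, using the device from Heath-Brown's work on $d(n)=d(n+1)$ [HB]. In Section 4 we construct two large sets of linear polynomials such that every pair, one from each set, yields a fibre of $\mathcal U$. The auxiliary kernel varies with the pair.

The theorem of Maynard and Tao [Ma] cannot force a prime into each of the two sets. We use their weights only to find many almost primes in both sets, all of whose prime factors split in $\mathbb Q(\sqrt{\lambda_i})$ (Proposition 3.4). McGrath [Mc] earlier combined such weights with correlations of sums of two squares. Finally, in Section 5 the Cauchy–Schwarz inequality produces a pair whose auxiliary kernel matches its large primes.

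### 1.5. Notation

We write $[a,b]_p\in\mathbb F_2$ for the Hilbert symbol and $[a/m]\in\mathbb F_2$ for the Jacobi symbol, both additively. A divisor $d$ of $n$ is *proper* if $1<d<n$. An integer is *$z$-rough* if all its prime factors exceed $z$. The average over a finite set is denoted $\mathbb E$.

Condition 1.1 is in force from now on. Modulo squares, $\lambda_1\lambda_2$ equals $1$ if $f$ or $g$ is constant, and equals $A$ otherwise. Hence neither $\lambda_i$ is a square. Let $\chi_i$ be the primitive Dirichlet character of $\mathbb Q(\sqrt{\lambda_i})$.

## 2. Preliminaries on Selmer groups

### 2.1. The coarse Rédei matrix

**Definition 2.1.** A *datum* is a finite set $S$ of primes, containing those that divide $2A\Delta$, together with $t_p\in\mathbb Z_p$ for $p\in S$, such that
$$p^2\nmid D(t_p),\qquad [f(t_p),D(t_p)]_p=0,\qquad \sum_{p\in S}[\ell_i(t_p),\lambda_i]_p=0\quad(i=1,2).$$
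An integer $t$ is *close* to the datum if $\ell_i(t)>0$ and $\ell_i(t)/\ell_i(t_p)\in\mathbb Z_p^{\times2}$ for $i=1,2$ and all $p\in S$.

An admissible point gives a datum for every such $S$, because $[f,fg]_p=[f,-g]_p$.

For $t$ close to a datum, write $\ell_i(t)=e_im_i$, where $e_i$ is composed of primes in $S$ and $m_i$ is prime to $S$. The $e_i$ do not depend on $t$, so we also view $m_i$ as the polynomial $\ell_i/e_i$. The integers $m_1$ and $m_2$ are coprime, and Hilbert reciprocity gives
$$[\lambda_i/m_i]=0.\tag{2.1}$$

Let $T$ be the set of $p\in S$ for which $\mathbb Q_p(\sqrt{D(t_p)})/\mathbb Q_p$ is ramified, and put $\mathcal B=T\cup\{m_1,m_2\}$. Let $\mathcal G\subset\mathbb Q(t)^\times/\mathbb Q(t)^{\times2}$ be generated by $-1$ and $\mathcal B$. It has dimension $\#\mathcal B+1$ and contains $f$ and $-D$. Define $R=(R_\beta)\colon\mathcal G\to\mathbb F_2^{\mathcal B}$ by
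$$R_\beta(d)=\sum_{p\mid\beta}[d(t),D(t)]_p .$$

For $d\in\mathcal G$, exactly one of the classes $d$ and $-Dd$ is represented by a polynomial not vanishing at $\theta_i$. Let $\partial_id$ be its value at $\theta_i$, which is an $S$-unit modulo squares. Since $[-D,D]_p=0$, we have
$$[d(t),D(t)]_p=v_p(m_i)\,[\partial_id/p]\qquad\text{for }p\mid m_i.\tag{2.2}$$
Thus $R_{m_i}(d)=[\partial_id/m_i]$, and $R$ does not depend on $t$. As $\partial_if=\lambda_i$, the kernel of $R$ contains the two-dimensional space $\langle -D,f\rangle$.

Call $I\subset\mathcal B$ a *relation* if $\sum_{\beta\in I}R_\beta=0$. The relations form a space of dimension $\dim\ker R-1$. By reciprocity, $\mathcal B$ is a relation.

For odd $\beta$ put $\beta^*=\pm\beta\equiv1\pmod4$. If $2\in T$, choose $2^*\in\{-4,\pm8\}$ so that $\prod_\beta\beta^*=D$ modulo squares; this equality is automatic if $2\notin T$. Put $D_I=\prod_{\beta\in I}\beta^*$. The extension generated by $\sqrt{D_I(t)}$ is unramified at all primes that divide no member of $I$. Applying this also to the complement $I^c$, reciprocity gives the following two facts.

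- The sum $\sum_{\beta\in I}R_\beta(-1)$ vanishes if and only if $D_I(t)>0$.
- For an odd prime $q$ dividing no member of $I$,
$$\sum_{\beta\in I}\sum_{p\mid\beta}[q,D(t)]_p=[D_I(t)/q].\tag{2.3}$$

Let $\partial_i^*I$ be the value at $\theta_i$ of $D_I$ if $m_i\notin I$, and of $D_{I^c}$ otherwise.

### 2.2. Shrinking the coarse kernel

The next argument is the Selmer reduction of [SD] and [Ha], in the form that we need.

**Proposition 2.2.** *Every datum can be enlarged to one with $\ker R=\langle -D,f\rangle$.*

*Proof.* We first prove two claims, using $\ell_2(\theta_1)=\Delta/a_1$ and $\ell_1(\theta_2)=-\Delta/a_2$.

**Claim 1.** If $d\in\mathcal G$ and $\partial_id\in\langle\lambda_i\rangle$ for both $i$, then $d\in\langle-D,f\rangle$.

After multiplying by $f$ if necessary, we have $\partial_2d=1$. The product $\partial_1d\cdot\partial_2d$ equals $A$ unless $d$ or $-Dd$ is constant. Since $A\notin\langle\lambda_1\rangle$, one of them is constant, and that constant is $\partial_2d=1$.

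**Claim 2.** If $I\ne\emptyset,\mathcal B$ is a relation, then $\partial_i^*I\notin\langle\lambda_i\rangle$ for some $i$.

If $I$ contains exactly one $m_i$, then $\partial_1^*I\cdot\partial_2^*I=-A$, which is not in $\langle\lambda_1,\lambda_2\rangle$. Otherwise we may assume that $I\subset T$. Then $c=D_I$ is a positive non-square constant, and $\partial_1^*I=\partial_2^*I=c$.

Suppose that $c=\lambda_1=\lambda_2$ modulo squares. Then $f$ or $g$ is constant, and $c\in\{f,-g\}\subset\ker R$. Let $p\in I$ be odd. The relation $I^c$, evaluated at $p$, gives $[D_{I^c}(t)/p]=0$ by (2.3). On the other hand, $0=R_p(c)=[-D_{I^c}(t)/p]$. So $p\equiv1\pmod4$. Hence $c$ is a sum of two squares, contrary to Condition 1.1. This proves Claim 2.

Now let $i\in\{1,2\}$, and let $q\notin S$ be a prime with $[\lambda_i/q]=0$. Choosing $t_q$ with $v_q(\ell_i(t_q))=1$ enlarges the datum; we say that we *add $q$ at $i$*. The new group is $\mathcal G\oplus\langle q\rangle$. The new kernel is cut out by $R_q$ and the old maps $R_\beta$, extended by the same formula. By (2.2) and (2.3),
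$$R_q(d)=[\partial_id/q]\quad(d\in\mathcal G),\qquad \sum_{\beta\in I}R_\beta(q)=[\partial_i^*I/q].$$

Suppose that $\dim\ker R\geq3$. It suffices to lower this dimension.

*Case 1: for some $i$ there are $d\in\ker R$ and a relation $I$ with $\partial_id,\ \partial_i^*I\notin\langle\lambda_i\rangle$.* By Dirichlet's theorem, we can add a prime $q$ at $i$ with $[\partial_id/q]=[\partial_i^*I/q]=1$. The new row and the new column each raise the rank by one, so the dimension of the kernel drops by one.

*Case 2: there is no such $i$.* By Claim 1, there are $d\in\ker R$ and $i$ with $\partial_id\notin\langle\lambda_i\rangle$. Every relation $I$ then has $\partial_i^*I\in\langle\lambda_i\rangle$. Let $j$ be the other index. There is a relation $I_0\ne\emptyset,\mathcal B$, and $\partial_j^*I_0\notin\langle\lambda_j\rangle$ by Claim 2.

Add a prime $q$ at $i$ with $[\partial_id/q]=1$. Every old relation kills the new column, so the dimension of the kernel is unchanged. Moreover $I_0$ remains a relation, after replacing $m_i$ by $q$ and $m_i/q$, and it has the same $\partial_j^*$. The new kernel contains an element $qd_0$ with $d_0\in\mathcal G$. Since $\partial_j(qd_0)$ has odd valuation at $q$, it is not in $\langle\lambda_j\rangle$. So Case 1 applies to the new datum. ∎

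### 2.3. A criterion for minimality

Fix a datum with $\ker R=\langle-D,f\rangle$. Fix a multiple $W$ of $8e_1e_2$ whose prime factors are exactly the members of $S$, and an integer $t_0$, such that every large $t\equiv t_0\pmod W$ is close to the datum.

Call a prime $q\equiv1\pmod W$ *neutral*. It is a square in $\mathbb Q_p$ for all $p\in S$, and every $S$-unit is a square modulo $q$.

**Lemma 2.3.** *Let $t$ be close to the datum, with $D(t)$ squarefree and $\chi_i(p)=1$ for all $p\mid m_i$, $i=1,2$. Suppose that the primes dividing $m_1m_2$ are partitioned as*
$$\mathcal P\sqcup\{p_1,\dots,p_h\}\sqcup\{P_1,P_2\},$$
*where $P_i\mid m_i$ and $\mathcal P$ consists of neutral primes. Suppose also that the kernel of the symmetric matrix*
$$N=\big([q',D(t)]_q\big)_{q,q'\in\mathcal P}$$
*is spanned by the standard basis vectors indexed by $s_1,\dots,s_h\in\mathcal P$, and that $[p_a/s_l]=1$ if and only if $a=l$. Then $\operatorname{Sel}(D(t))=\langle-D(t),f(t)\rangle$.*

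*Proof.* We suppress $t$. By (2.2) and the definition of a datum, $\langle-D,f\rangle\subset\operatorname{Sel}(D)$.

Let $d\in\operatorname{Sel}(D)$. Modulo squares, write $d=d_0d_1$, where $d_0\in\mathcal G$ and $d_1$ is a product of primes from $\mathcal P\cup\{p_1,\dots,p_h\}$. For $q\in\mathcal P$ we have $[d_0,D]_q=0$ by (2.2), and so $[d_1,D]_q=0$. The row of $N$ indexed by $s_l$ vanishes, so taking $q=s_l$ shows that $p_l\nmid d_1$. Hence $d_1\in\ker N$, that is, $d_1$ is a product of some of the $s_l$.

Let $s\in\mathcal P$. We have $[s,D]_p=0$ for $p\in S$. For $p\mid m_i$ the integer $D/\ell_i$ is congruent modulo $p$ to an $S$-unit, so $[s,D]_p=[s,\ell_i]_p$. For $p\nmid m_i$ we have $[s,\ell_i]_p=0$; when $p=s$, this is because $\ell_i$ is then congruent modulo $s$ to an $S$-unit. Reciprocity now gives $\sum_{p\mid m_i}[s,D]_p=0$.

It follows that $R(d_0)=0$, so $d_0\in\langle-D,f\rangle$ and $d_1\in\operatorname{Sel}(D)$. Finally, $[d_1,D]_{p_l}=0$ shows that $s_l\nmid d_1$. Thus $d_1=1$. ∎

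## 3. Analytic preliminaries

A *$w$-normalised system* is a list of integer polynomials $L_j(n)=A_jn+B_j$, $1\le j\le K$, with characters $\psi_j\in\{\chi_1,\chi_2\}$, such that:

- $A_j>0$, and the prime factors of $A_j$ are exactly the primes $p\le w$;
- $\gcd(A_j,B_j)=1$, the conductor of $\psi_j$ divides $A_j$, and $\psi_j(B_j)=1$;
- for $j\ne j'$, the integer $A_jB_{j'}-A_{j'}B_j$ is non-zero and has no prime factor exceeding $w$.

The values $L_j(n)$ are then $w$-rough and pairwise coprime. We always take $K$ large, then $w$ large in terms of $K,\chi_1,\chi_2$, and then $X$ large in terms of everything else.

### 3.1. Correlations of twisted divisor functions

Write $r_\chi(n)=\sum_{d\mid n}\chi(d)$, which is non-negative for quadratic $\chi$. The next two lemmas are variants of classical results of Selberg and Hooley [Ho] and of Estermann [Es].

**Lemma 3.1.** *Let $\chi\in\{\chi_1,\chi_2\}$. If the conductor of $\chi$ divides $k$, $k\le Y^{0.55}$, $\gcd(a,k)=1$ and $\chi(a)=1$, then*
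$$\sum_{\substack{n\le Y\\ n\equiv a\ (k)}}r_\chi(n)=2L(1,\chi)\prod_{p\mid k}\Big(1-\frac{\chi(p)}p\Big)\frac Yk+O_\chi\Big(\frac{Y^{0.99}}k\Big).$$

*Proof.* If $dd'\equiv a\pmod k$ then $\chi(d)=\chi(d')$. Squares contribute $O(Y^\epsilon(1+\sqrt Y/k))$ pairs with $d=d'$. Apart from these, the sum is
$$2\sum_{\substack{d\le\sqrt Y\\ (d,k)=1}}\chi(d)\Big(\frac{Y/d-d}k+\beta\Big(\frac{d-a\bar d}k\Big)-\beta\Big(\frac{Y/d-a\bar d}k\Big)\Big),$$
where $\beta(x)=\{x\}-\frac12$ and $d\bar d\equiv1\pmod k$. The first term gives the main term, with error $O(Y^{1/2+\epsilon}/k)$.

The terms involving $\beta$ may be bounded trivially if $k\le Y^{0.45}$, and so may those with $d\le Y^{0.44}$. For the rest, fix $d$ modulo the conductor, and let $1\le h\le Y^{0.06}$. By completion and Weil's bound for Kloosterman sums, the sum of $e^{2\pi i(h'd-ha\bar d)/k}$ over any subinterval of $[1,\sqrt Y]$ is
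$$\ll Y^\epsilon(1+\sqrt Y/k)(hk)^{1/2}\ll Y^{0.31},$$
uniformly in $h'\in\mathbb Z$. Inserting the factor $e^{2\pi ihY/(dk)}$ by partial summation costs $O(Y^{0.62}/k)$. By the Erdős–Turán inequality, the terms involving $\beta$ contribute $O(Y^{0.44}+Y^{0.93}\log Y/k)$. ∎

**Lemma 3.2.** *Let $L,L'$ be distinct members of a $w$-normalised system, with characters $\psi,\psi'$. Put $\sigma_p=1-\psi(p)/p$ and $\sigma'_p=1-\psi'(p)/p$. For squarefree $w$-rough $q\le X^{0.001}$ and any $a$,*
$$\sum_{\substack{X<n\le2X\\ n\equiv a\ (q)}}r_\psi(L(n))\,r_{\psi'}(L'(n))=\mathfrak SX\prod_{p\mid q}\mu_p(a)+O(X^{0.992}),$$
*where the implied constant depends only on the system, and*
$$\mathfrak S=4\prod_{p>w}\frac{1-\psi\psi'(p)p^{-2}}{\sigma_p\sigma_p'},\qquad \mu_p(a)=\frac{(\sigma_p+\psi(p)\mathbf 1_{p\mid L(a)})(\sigma_p'+\psi'(p)\mathbf 1_{p\mid L'(a)})}{p-\psi\psi'(p)/p}.$$

*Proof.* Replace $r_{\psi'}(L'(n))$ by $2\sum\psi'(d)$, summed over $d\mid L'(n)$ with $d^2<L'(n)$. This costs $O(X^{1/2+\epsilon})$. For each $d\ll\sqrt X$ that occurs, $n$ runs over one class modulo $k=\operatorname{lcm}(q,d)$ in an interval of some length $X_d$. The length $X_d$ is non-increasing in $d$, and equals $X$ for $d\le\sqrt X/2$.

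Put $q_1=\gcd(q,L(a))$, which is prime to $d$. Write $L(n)=q_1m$, so that $m$ runs over a reduced class modulo $A_Lk/q_1$, where $A_L$ is the leading coefficient of $L$. We use the Hecke relation
$$r_\psi(q_1m)=\sum_{b\mid(q_1,m)}\mu(b)\psi(b)\,r_\psi(q_1/b)\,r_\psi(m/b).$$
If $r_\psi(q_1/b)\neq0$, then $\psi(m/b)=1$ and Lemma 3.1 applies. The sum of $r_\psi(L(n))$ over our $n$ is therefore
$$2\prod_{p>w}\sigma_p^{-1}\cdot\frac{X_d}k\prod_{p\mid k}\big(\sigma_p+\psi(p)\mathbf 1_{p\mid q_1}\big)+O\Big(\frac{qX^{0.99}}k\Big).$$
The errors sum to $O(qX^{0.99}\log X)$.

In the main term, the dependence on $d$ is through $\sum_dX_dh(d)$, where $h$ is multiplicative and supported on $w$-rough integers. Explicitly,
$$h(p^e)=\begin{cases}\psi'(p)^e\sigma_pp^{-e},&p\nmid q,\\ \psi'(p)^ep^{1-e}\,\mathbf 1_{p\mid L'(a)},&p\mid q.\end{cases}$$
The function $h$ is the convolution of $\psi'(d)/d$ with a function $h_0$ satisfying $\sum|h_0(d)|d^{1/2}\ll q$. Hence $\sum_{d>y}h(d)\ll qy^{-1/2}$, and $\sum_dX_dh(d)=X\sum_dh(d)+O(qX^{3/4})$.

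The Euler factor of $\sum_dh(d)$ is $(1-\psi\psi'(p)p^{-2})/\sigma_p'$ if $p\nmid q$, and $(\sigma_p'+\psi'(p)\mathbf 1_{p\mid L'(a)})/\sigma_p'$ if $p\mid q$. The formula follows. ∎

### 3.2. Maynard–Tao weights

Let $\phi(y)=1/y$ on $[(20K\log K)^{-1},\frac14]$, and $\phi=0$ elsewhere. Put
$$\xi=\Big(\int\phi\Big)^2\Big/\int\phi^2\asymp\frac{\log K}K .$$
A random variable with density proportional to $\phi^2$ has mean at most $1/(8K)$. So a sum of at most $K$ independent copies is at most $\frac12$ with probability at least $\frac34$.

Now approximate $\prod_j\phi(y_j)\cdot\mathbf 1_{\sum y_j\le1}$ in $L^2$. We obtain a smooth symmetric function $G$, supported in the simplex $\{y_j\geq0,\ \sum y_j\le1\}$, such that for $r=0,1,2$,
$$\mathcal I_r:=\int\Big(\int G\,dy_1\cdots dy_r\Big)^2dy_{r+1}\cdots dy_K\ \in\ \big[\tfrac12,2\big]\cdot\xi^r\Big(\int\phi^2\Big)^K.\tag{3.1}$$

Put $F(y)=\int_{y'_j\geq y_j\ \forall j}G(y')\,dy'$. Let $Z$ be a small fixed power of $X$, and define
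$$\nu(n)=\bigg(\sum_{d_j\mid L_j(n)\ \forall j}\mu(d_1)\cdots\mu(d_K)\,F\Big(\frac{\log d_1}{\log Z},\dots,\frac{\log d_K}{\log Z}\Big)\bigg)^2 .$$
Let $\mathbf P$ be the probability measure on the integers in $(X,2X]$ proportional to $\nu$, and let $\mathbf E$ be its expectation.

We use the fundamental lemma of the sieve [IK, Lemma 6.3] in the following form. There is an absolute constant $s_0\geq4$ such that for every large $z$ there are weights $\omega_e^\pm\in[-1,1]$, supported on squarefree $e\le z^{s_0/2}$ composed of primes $p\le z$, with these properties:

- $\omega_1^\pm=1$, and $\sum_{e\mid m}\omega_e^-\le0\le\sum_{e\mid m}\omega_e^+$ whenever $m$ is not $z$-rough;
- if $h$ is multiplicative with $0\le h(p)\le\min(\frac12,\frac5p)$, then both sums $\sum_e\omega_e^\pm h(e)$ lie in $[\frac12,2]\cdot\prod_{p\le z}(1-h(p))$.

**Lemma 3.3.** *Let $I\subset\{1,\dots,K\}$ with $\#I\le2$, let $0<\gamma\le\frac12$, and suppose that $z:=X^{\gamma/s_0}\geq Z$. Let $c_n\geq0$. Suppose that*
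$$\sum_{\substack{X<n\le2X\\ q_j\mid L_j(n)\ \forall j}}c_n=Y\prod_j\prod_{p\mid q_j}h_j(p)+O(YX^{-2\gamma})$$
*whenever $q_1\cdots q_K\le X^\gamma$ is squarefree and composed of primes in $(w,z]$. Here $h_j(p)\geq0$ and $h_j(p)=1/p+O(p^{-2})$, except that for $j\in I$ we also allow $h_j(p)=(1+\psi_j(p))/p+O(p^{-2})$. Then*
$$\mathbf E\big[c_n\cdot\mathbf 1(L_j(n)\text{ is }z\text{-rough for all }j\in I)\big]\asymp\frac YX\Big(\frac{\xi\log Z}{\log z}\Big)^{\#I},$$
*with absolute implied constants. The estimate is uniform over sequences that satisfy the hypothesis with the same implied constants.*

*Proof.* On the integers being counted, $\nu$ equals the weight $\nu_I$ obtained by setting $d_j=1$ for $j\in I$. Bound the roughness condition above and below by $\Omega^\pm=\sum_{e\mid\prod_{j\in I}L_j(n)}\omega_e^\pm$, and expand $\Omega^\pm\nu_I$.

To express the result, take independent random variables $\tau_p\in\{0,1,\dots,K\}$ for $w<p\le z$, with $\tau_p=j$ having probability $h_j(p)$ for $j\geq1$. Read the event $\tau_p=j$ as "$p\mid L_j$". No prime divides two of the $L_j(n)$, so
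$$\sum_nc_n\Omega^\pm(n)\nu_I(n)=Y\,\mathsf E[\Omega^\pm\nu_I]+O(YX^{-\gamma/2}),$$
where $\mathsf E$ is the expectation in this model.

Let $\mathcal E=\{p:\tau_p\in I\}$ and $\mathcal N=\mathsf E[\nu_I\mathbf 1_{\mathcal E=\emptyset}]$. Put $h_I=\sum_{j\in I}h_j$, and let $h_0(p)$ be the probability that $\tau_p=0$. The weight $\nu_I$ is non-negative, and it does not distinguish $\tau_p\in I$ from $\tau_p=0$. Hence for every set $E$ of primes,
$$0\le\mathsf E[\nu_I\mathbf 1_{\mathcal E=E}]\le\mathcal N\prod_{p\in E}\frac{h_I(p)}{h_0(p)},$$
with equality on the right if $E=\emptyset$. For $E\neq\emptyset$ we have $\Omega^-(E)\le0$. So, with $h=h_I/(h_I+h_0)$,
$$\mathsf E[\Omega^-\nu_I]\geq\mathcal N\sum_E\Omega^-(E)\prod_{p\in E}\frac{h_I(p)}{h_0(p)}=\mathcal N\,\frac{\sum_e\omega_e^-h(e)}{\prod_p(1-h(p))}\geq\frac{\mathcal N}2 .$$
In the same way, $\mathsf E[\Omega^+\nu_I]\le2\mathcal N$.

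It remains to estimate $\mathcal N$. The event $\mathcal E=\emptyset$ has probability $\asymp(\log w/\log z)^{\#I}$. Conditionally on it, $\tau_p=j\notin I$ has probability $h_j'(p)=1/p+O(p^{-2})$. We may extend the model to $p>z$ with $h_j'(p)=1/p$, since these primes do not affect $\nu_I$.

We now compute as in [Po, Lemma 4.1]. Let $F_I$ be the restriction of $F$ to $y_j=0$ for $j\in I$. For $y_j\geq0$ write
$$F_I(y)=\int\hat F(\zeta)\,e^{-\sum_j(1+i\zeta_j)y_j}\,d\zeta,$$
with $\hat F$ rapidly decreasing. Put $\alpha_j=(1+i\zeta_j)/\log Z$, and define $\alpha_j'$ similarly from $\zeta'_j$. The conditional expectation of $\nu_I$ is
$$\iint\hat F(\zeta)\hat F(\zeta')\prod_{p>w}\Big(1-\sum_{j\notin I}h_j'(p)\big(p^{-\alpha_j}+p^{-\alpha_j'}-p^{-\alpha_j-\alpha_j'}\big)\Big)\,d\zeta\,d\zeta' .$$
The Euler product is $O((\log Z)^{3K})$, so we may restrict to $|\zeta|,|\zeta'|\le\sqrt{\log Z}$. In that range, comparison with the Riemann zeta function shows that the product equals
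$$(\mathfrak c+o(1))\,B^{\#I-K}\prod_{j\notin I}\frac{(1+i\zeta_j)(1+i\zeta_j')}{2+i\zeta_j+i\zeta_j'}.$$
Here $\mathfrak c=1+O_K(1/w)$ does not depend on $\zeta,\zeta'$, and
$$B=\log Z\prod_{p\le w}(1-1/p)\asymp\frac{\log Z}{\log w}.$$
Integrating the product over $j$ against $\hat F(\zeta)\hat F(\zeta')$ gives the squared $L^2$-norm of the full mixed derivative of $F_I$, which is $\mathcal I_{\#I}$. By (3.1),
$$\mathcal N\asymp B^{-K}\,\mathcal I_0\,\Big(\frac{\xi\log Z}{\log z}\Big)^{\#I}.$$
The case $I=\emptyset$, $c_n=1$ gives $\sum_n\nu(n)\asymp XB^{-K}\mathcal I_0$, and we divide by this. ∎

### 3.3. Split almost primes

Put $\delta=0.001/s_0$ and $J=\lceil2/\delta\rceil$. Given $\eta>0$, say that the index $j$ is *good* for $n\in(X,2X]$ if:

- $L_j(n)$ is squarefree and $X^\delta$-rough;
- $\psi_j(p)=1$ for every prime $p\mid L_j(n)$;
- $L_j(n)$ has no divisor in $(X^{1/2-\eta},X^{1/2+\eta})$.

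An $X^\delta$-rough value $L_j(n)$ has at most $J$ prime factors.

**Proposition 3.4.** *There are absolute constants $\eta>0$ and $C$ such that the following hold with $Z=X^{\eta/s_0}$ and $\varpi=\log K/K$. For $j\ne j'$:*

1. *$\mathbf P(j\text{ is good})\le C\varpi$;*
2. *$\varpi^2/C\le\mathbf P(j\text{ and }j'\text{ are good})\le C\varpi^2$;*
3. *if $Q$ divides both $A_j$ and $A_{j'}$, and $b\in(\mathbb Z/Q)^\times$, then*
$$\mathbf E\big[\mathbf 1(j,j'\text{ good})\cdot\#\{(d,d'):dd'\equiv b\ (\mathrm{mod}\ Q)\}\big]\le C\varpi^2/\varphi(Q),$$
*where $d$ and $d'$ run over the proper divisors of $L_j(n)$ and $L_{j'}(n)$.*

*Proof.* Let $\eta\le0.001$. Lemma 3.3 with $c_n=1$ and $\gamma=0.001$ gives (1) and the upper bound in (2).

For the lower bound take $c_n=r_{\psi_j}(L_j(n))r_{\psi_{j'}}(L_{j'}(n))$ and $\gamma=0.001$. Lemma 3.2 verifies the hypothesis of Lemma 3.3, with $Y=\mathfrak SX\geq X$. On rough values $c_n\le4^J$. So, with probability $\gg(\xi\eta)^2$, both values are $X^\delta$-rough and $c_n\ne0$.

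Only $O(X^{1-\delta})$ integers $n$ give a rough value that is not squarefree. These are negligible, since $\nu(n)\ll X^\epsilon$. For squarefree values, $c_n\ne0$ gives the second requirement of goodness.

For the third requirement, let $d\in(X^{1/2-\eta},X^{1/2+\eta})$ be $X^\delta$-rough, and apply Lemma 3.3 with $c_n=\mathbf 1_{d\mid L_j(n)}$ and $\gamma=0.001$. The sum of $1/d$ over such $d$ is $O(\eta)$, by the fundamental lemma. The same applies to $j'$. So the probability that both values are rough and the third requirement fails is $O(\eta(\xi\eta)^2)$. All these implied constants are independent of $\eta$. We fix $\eta$ small enough, and (2) follows.

For (3), replace $d$ or $d'$ by its complementary divisor where necessary, so that both are at most $X^{1/2-\eta}$. The values $L_j(n)$ and $L_{j'}(n)$ are constant modulo $Q$. So in each of the four resulting cases, the class of $d$ modulo $Q$ is determined by that of $d'$.

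Fix coprime $X^\delta$-rough $d,d'\le X^{1/2-\eta}$, and apply Lemma 3.3 with $c_n=\mathbf 1_{d\mid L_j(n),\ d'\mid L_{j'}(n)}$ and $\gamma=\eta$. The pair contributes $O(\xi^2/dd')$. Each of $d,d'$ is a product of between $1$ and $J$ primes from $(X^\delta,X]$. By Mertens' theorem for progressions, the sum of $1/d$ over such products in one class modulo $Q$ is $O(1/\varphi(Q))$, and the sum of $1/d'$ over all of them is $O(1)$. ∎

## 4. Fibres that share their large primes

We keep $W$ and $t_0$ from Section 2.3, and $J$ and $C$ from Section 3.3.

### 4.1. Setup

Put $H=2J$. Let $\Xi=\mathbb F_2^r$, with its standard dot product, where $r$ is so large that
$$2^{H+H^2+1}\,C\,(\#\Xi)^{-1/4}<\frac1{CJ^2}.\tag{4.1}$$
Let $\mathcal L$ and $\mathcal R$ be disjoint copies of $\Xi^H\times\{1,\dots,k\}$, and call their elements *vertices*. Write $\rho(u),\sigma(v)\in\Xi^H$ for the first components of $u\in\mathcal L$ and $v\in\mathcal R$. There are $K=2k(\#\Xi)^H$ vertices. We take $k$ so large that Section 3 applies and
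$$k\varpi=\frac{\log K}{2(\#\Xi)^H}\geq\#\Xi.\tag{4.2}$$

We choose three kinds of neutral primes, which together we call *auxiliary*.

*Markers.* Choose distinct neutral primes $s(l,x,y)$, for $1\le l\le H$ and $x,y\in\Xi$, each a square modulo all the others. Let $Q$ be their product. Put
$$I_u=\{s(l,x,y):x=\rho(u)_l,\ x\cdot y=0\},\qquad I_v=\{s(l,x,y):y=\sigma(v)_l\}.$$

*Links.* Put $W_1=K!\,WQ^2$. By Green and Tao [GT, Theorem 1.2], a set of primes of positive relative density contains arbitrarily long arithmetic progressions. Take a progression of $(K/2)^2$ primes congruent to $1$ modulo $a_1a_2W_1$, and arrange it in a square array. This gives integers $z_u,z_v$ such that the numbers
$$c_{uv}=1+a_1a_2W_1(z_v-z_u)\qquad(u\in\mathcal L,\ v\in\mathcal R)$$
are distinct primes. These are the links.

*Guards.* A guard is attached to a vertex and has a marker or link as its *target*. Each vertex $j$ receives one guard for each link having $j$ as an index, and one for each marker outside $I_j$. Choose the guards successively, by Dirichlet's theorem, to be distinct neutral primes larger than all the links. Each is to be a non-square modulo its target, and a square modulo every other marker, link and earlier guard.

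Define
$$\Lambda_u(m)=\ell_1(m+\Delta W_1z_u),\qquad\Lambda_v(m)=\ell_2(m+\Delta W_1z_v),$$
so that
$$a_1\Lambda_v-a_2\Lambda_u=\Delta c_{uv}.\tag{4.3}$$
Let $p\notin S$ be prime. If $p$ divides $\Lambda_u(m)$ and $\Lambda_v(m)$, then $p=c_{uv}$. If $p$ divides $\Lambda_u(m)$ and $\Lambda_{u'}(m)$, then $p\mid c_{uv}-c_{u'v}$ for all $v$, and similarly for two vertices of $\mathcal R$.

### 4.2. The congruence conditions

Let $w$ exceed all auxiliary primes and all primes in $S$, and be large enough for Section 3. Choose a large integer $m_0$ satisfying the following conditions.

1. We have $m_0\equiv t_0\pmod W$.
2. Each marker $s$ divides $\ell_1(m_0)$ exactly once, with $\ell_1(m_0)/s$ a square modulo $s$. The same then holds for every $\Lambda_u(m_0)$, and $s$ divides no $\Lambda_v(m_0)$.
3. Each link $c_{uv}$ divides both $\Lambda_u(m_0)$ and $\Lambda_v(m_0)$ exactly once. By (4.3), it divides no other $\Lambda_j(m_0)$.
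4. Each guard $q$ of a vertex $j$ divides $\Lambda_j(m_0)$ exactly once, and so divides no other $\Lambda_{j'}(m_0)$. The quotient $\Lambda_j(m_0)/q$ is a non-square modulo $q$ if $j\in\mathcal R$ and the target of $q$ is a marker. Otherwise it is a square.
5. No other prime $p\le w$ outside $S$ divides any $\Lambda_j(m_0)$.

In (3), only two of the lifts to $c_{uv}^2$ of the common root are excluded. In (5), $p$ is odd, and at most two classes are excluded if $p\le K$, and at most $K$ otherwise. So $m_0$ exists by the Chinese remainder theorem.

Put $M=W^2\prod_{p\le w}p^2$. Conditions (1)–(5) persist for $m=m_0+Mn$. Write
$$\Lambda_j(m_0+Mn)=E_j\,L_j(n),$$
where $E_j$ is the part of $\Lambda_j(m_0)$ composed of primes $p\le w$. Thus $E_j$ is $e_1$ or $e_2$ times a product of distinct auxiliary primes. Attach $\chi_1$ to the vertices of $\mathcal L$, and $\chi_2$ to those of $\mathcal R$.

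The $L_j$ form a $w$-normalised system. Indeed, their leading coefficients are divisible by $W\prod_{p\le w}p$, and in particular by $Q$. The condition $\psi_j(B_j)=1$ follows from (2.1) and the neutrality of the auxiliary primes. The condition on the resultants follows from (4.3).

### 4.3. The kernel attached to a pair of vertices

**Lemma 4.1.** *Let $u\in\mathcal L$ and $v\in\mathcal R$ be good for $n$, and let $m=m_0+Mn$. There is an integer $t\equiv t_0\pmod W$ with*
$$\ell_1(t)=\Lambda_u(m)/c_{uv},\qquad\ell_2(t)=\Lambda_v(m)/c_{uv}.$$
*The integer $D(t)$ is squarefree. Its prime factors outside $S$ are those of $L_u(n)L_v(n)$, together with a set $\mathcal P$ of auxiliary primes. The kernel of the matrix $N$ of Lemma 2.3 is spanned by the basis vectors indexed by*
$$I_u\cap I_v=\{s(l,\rho_l,\sigma_l):\rho_l\cdot\sigma_l=0\},\qquad\text{where }\rho=\rho(u),\ \sigma=\sigma(v).$$

*Proof.* Define $t\in\mathbb Q$ by the first equation. The second follows from (4.3). We have $a_1t\in\mathbb Z$, and
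$$c_{uv}t=m+\Delta W_1z_u-b_1a_2W_1(z_v-z_u).$$
Since $c_{uv}\equiv1\pmod{a_1W}$, it follows that $t$ is an integer congruent to $t_0$ modulo $W$.

The set $\mathcal P$ consists of all the markers, the links $c_{uv'}$ and $c_{u'v}$ other than $c_{uv}$, and the guards of $u$ and $v$. Each divides $D(t)$ once, so $D(t)$ is squarefree.

An off-diagonal entry of $N$ is a Legendre symbol. It equals $1$ between a guard and its target, is unknown between two links, and vanishes otherwise.

For the diagonal, let $q\in\mathcal P$ divide $\Lambda_j(m)$, where $j\in\{u,v\}$, and let $\ell_i$ be the corresponding polynomial. Then $D(t)/\ell_i(t)$ is congruent modulo $q$ to an $S$-unit, so
$$N_{qq}=[(\Lambda_j(m)/q)\,/\,q]+[c_{uv}/q].$$
This is $0$ for markers. It is $1$ for the two guards of $c_{uv}$, and for the guards of $v$ whose target is a marker. It is $0$ for all other guards.

Let $(x_q)\in\ker N$. Since $c_{uv}\notin\mathcal P$, the rows of its two guards force their own coordinates to vanish. Each link $c\in\mathcal P$ has exactly one guard in $\mathcal P$, whose row forces $x_c=0$. The row of $c$ then forces the coordinate of that guard to vanish.

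What remains is block diagonal, with one block for each marker $s$ and its guards. According as $s$ is guarded by neither vertex, by $u$ only, by $v$ only, or by both, the block is
$$(0),\qquad\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\begin{pmatrix}0&1\\1&1\end{pmatrix},\qquad\begin{pmatrix}0&1&1\\1&0&0\\1&0&1\end{pmatrix}.$$
Only the first is singular, and it occurs exactly when $s\in I_u\cap I_v$. ∎

## 5. Combinatorics of the residue symbols

Say that a good vertex $j$ has *type* $\alpha$ if $L_j(n)$ has $\alpha+1$ prime factors, so that $0\le\alpha<J$. Suppose that $u$ and $v$ have types $\alpha$ and $\alpha'$, and put $h=\alpha+\alpha'\le H$. Let $p_1<\dots<p_\alpha$ be the prime factors of $L_u(n)$ other than the largest, and let $p_{\alpha+1}<\dots<p_h$ be those of $L_v(n)$ other than the largest.

Write $\rho=\rho(u)$, $\sigma=\sigma(v)$ and $s_l=s(l,\rho_l,\sigma_l)$. Call $(u,v)$ *matched* if

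- $\rho_l\cdot\sigma_l=0$ for $l\le h$, and $\rho_l\cdot\sigma_l=1$ for $h<l\le H$;
- for $a,l\le h$, we have $[p_a/s_l]=1$ if and only if $a=l$.

**Proposition 5.1.** *For every large $X$, some $n\in(X,2X]$ has a matched pair of good vertices.*

*Proof.* Let $\vartheta_u$ be $\varpi^{-1}$ times the indicator that $u$ is good of type $\alpha$, and define $\vartheta_v$ similarly with $\alpha'$. By Proposition 3.4(2) and the pigeonhole principle, we can choose $\alpha$ and $\alpha'$ so that
$$\mathbf E\,\mathbb E_{u,v}\,\vartheta_u\vartheta_v\geq\frac1{CJ^2}.\tag{5.1}$$

For vertices of these types, being matched prescribes $H+h^2$ signs. Its indicator is therefore
$$2^{-H-h^2}\sum_{E\subset\{1,\dots,H\}}\ \sum_{Z_1,\dots,Z_h\subset\{1,\dots,h\}}\pm\,\varepsilon_E(\rho,\sigma)\prod_{l\le h}\Big(\frac{d_{u,l}\,d_{v,l}}{s_l}\Big).$$
Here $\varepsilon_E(\rho,\sigma)=(-1)^{\sum_{l\in E}\rho_l\cdot\sigma_l}$, and $d_{u,l}$ and $d_{v,l}$ are the products of the $p_a$, $a\in Z_l$, with $a\le\alpha$ and $a>\alpha$ respectively. The sign depends only on $E$ and the $Z_l$.

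Multiply by $\vartheta_u\vartheta_v$ and average over $n$, $u$ and $v$. Apart from the common factor $2^{-H-h^2}$, the term in which all the sets are empty is the left side of (5.1). By (4.1), it suffices to bound every other term by $2C(\#\Xi)^{-1/4}$.

Such a term is $\pm\,\mathbf E\,\mathbb E_{\rho,\sigma}\,\varepsilon_E\Phi\Psi$, where
$$\Phi=\mathop{\mathbb E}_{u:\,\rho(u)=\rho}\vartheta_u\prod_{l\le h}\Big(\frac{d_{u,l}}{s_l}\Big),\qquad\Psi=\mathop{\mathbb E}_{v:\,\sigma(v)=\sigma}\vartheta_v\prod_{l\le h}\Big(\frac{d_{v,l}}{s_l}\Big).$$
Write $\|\cdot\|$ for the $L^2$-norm in $(n,\rho,\sigma)$. The coordinates of $\sigma$ are independent, so
$$\|\Phi\|^2=\mathbb E_\rho\mathop{\mathbb E}_{\rho(u)=\rho(u')=\rho}\mathbf E\Big[\vartheta_u\vartheta_{u'}\prod_{l\le h}\Gamma_{l,\rho_l}(d_{u,l}d_{u',l})\Big],\qquad\Gamma_{l,x}(b)=\mathop{\mathbb E}_{y\in\Xi}\Big(\frac b{s(l,x,y)}\Big).$$
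The terms with $u=u'$ contribute at most $C/(k\varpi)\le C/\#\Xi$, by Proposition 3.4(1) and (4.2). The others contribute at most $C$, by Proposition 3.4(2). Thus $\|\Phi\|^2\le2C$, and likewise $\|\Psi\|^2\le2C$.

Suppose that some $Z_l$ meets $\{1,\dots,\alpha\}$. Then $d_{u,l}$ and $d_{u',l}$ are proper divisors. The function $\Gamma_{l,x}$ is the average of $\#\Xi$ distinct characters modulo $Q$, so its mean absolute value on $(\mathbb Z/Q)^\times$ is at most $(\#\Xi)^{-1/2}$. By Proposition 3.4(3), the terms with $u\ne u'$ contribute at most $C(\#\Xi)^{-1/2}$. Hence $\|\Phi\|^2\le2C(\#\Xi)^{-1/2}$, and Cauchy–Schwarz gives the required bound. If some $Z_l$ meets $\{\alpha+1,\dots,h\}$, the same argument applies to $\Psi$.

In the remaining case, every $Z_l$ is empty and $E$ is not. Then $\Phi$ does not depend on $\sigma$, and $\Psi$ does not depend on $\rho$. The matrix $((-1)^{x\cdot y})_{x,y\in\Xi}$ has orthogonal rows, so the term is at most $(\#\Xi)^{-1/2}\|\Phi\|\|\Psi\|\le2C(\#\Xi)^{-1/2}$ in absolute value. ∎

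*Proof of Theorem 1.2.* The admissible point gives a datum with $S\supset S_0$, which we enlarge by Proposition 2.2. Choose $W$ and $t_0$ so that $t\equiv t_0\pmod W$ implies the required approximation.

For each large $X$, Proposition 5.1 gives a matched pair, and Lemma 4.1 gives a corresponding integer $t\equiv t_0\pmod W$ with $t\gg X$. For this $t$, the kernel of $N$ is spanned by $s_1,\dots,s_h$. Every prime dividing $m_i$ is neutral or divides a good value, so $\chi_i$ takes the value $1$ on it. Lemma 2.3 therefore applies, with $P_1$ and $P_2$ the largest prime factors of $L_u(n)$ and $L_v(n)$. ∎

## 6. Hasse principle for pencils of affine conics

The following argument goes back to Legendre and Dirichlet.

**Lemma 6.1.** *Let $f_0,g_0$ be integers such that $D_0=f_0g_0>1$ is squarefree and $\operatorname{Sel}(D_0)=\{1,f_0,-g_0,-D_0\}$. Then $f_0x^2-g_0y^2=1$ has infinitely many integer solutions.*

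*Proof.* Let $(u,v)$ be the least solution of $u^2-D_0v^2=1$ in positive integers.

Suppose that $u$ is even. Then $D_0\equiv3\pmod4$, and $u+1=dx^2$, $u-1=d'y^2$ with $dd'=D_0$. So $2d$ is the norm of $dx+y\sqrt{D_0}$ and lies in $\operatorname{Sel}(D_0)$. This is impossible, since all elements of that group are odd.

Thus $u$ is odd, and $(u+1)/2=dx^2$, $(u-1)/2=d'y^2$ with $dd'=D_0$. Then $dx^2-d'y^2=1$, so $d\in\operatorname{Sel}(D_0)$, and $d>1$ by minimality. Hence $(d,d')$ is $(f_0,g_0)$ or $(-g_0,-f_0)$. Either way $f_0x^2-g_0y^2=1$ has a solution. The powers of $u+v\sqrt{D_0}$ produce infinitely many more. ∎

*Proof of Theorem 1.3.* Clearly (3) implies (2), and (2) implies (1) by Hilbert reciprocity. Assume (1). By Theorem 1.2 and Lemma 6.1, infinitely many smooth fibres each contain infinitely many points of $\mathcal U(\mathbb Z)^+$. This gives (3). ∎

## 7. Hasse principle for the negative Pell equation

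*Proof of Corollary 1.4.* Clearly (2) implies (1). If (1) holds, then $at+b$ and $ct+d$ are positive and their product divides $x^2+1$, which gives (3).

Assume (3). Put $\ell_1=at+b$, $\ell_2=ct+d$, $f=-1$ and $g=-\ell_1\ell_2$. Then $A=ac$ is not a square. In particular $\ell_1\ne\ell_2$, so $\Delta\ne0$. We have $\lambda_1=\lambda_2=-1$, and Condition 1.1 holds.

For odd $p$, choose $t_p$ with $p\nmid D(t_p)$. The fibre over $t_p$ has a smooth point modulo $p$, and hence a $\mathbb Z_p$-point.

For $p=2$, let $t_2$ be the integer in (3), so that $4\nmid D(t_2)$. The number $D(t_2)$ equals $1$, $5$, $2$ or $10$ up to the square of a $2$-adic unit. So the fibre has a $\mathbb Z_2$-point with $x=0$, $2$, $1$ or $3$ respectively.

Every symbol $(\ell_i(t_p),-1)_p$ is trivial, so this point is admissible. Theorem 1.2 and Lemma 6.1 give (2). ∎

## References

[AW] N. Achenjang and K. Woo, *Prime values of linear forms and a quadratic form: one proof and two arithmetic applications*, arXiv:2611.16062.

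[Es] T. Estermann, *An asymptotic formula in the theory of numbers*, Proc. London Math. Soc. (2) 34 (1932).

[FK] É. Fouvry and J. Klüners, *On the negative Pell equation*, Ann. of Math. 172 (2010).

[GT] B. Green and T. Tao, *The primes contain arbitrarily long arithmetic progressions*, Ann. of Math. 167 (2008).

[GTZ] B. Green, T. Tao and T. Ziegler, *An inverse theorem for the Gowers $U^{s+1}[N]$-norm*, Ann. of Math. 176 (2012).

[Ha] Y. Harpaz, *Integral points on conic log K3 surfaces*, J. Eur. Math. Soc. 21 (2019).

[HB] D. R. Heath-Brown, *The divisor function at consecutive integers*, Mathematika 31 (1984).

[Ho] C. Hooley, *An asymptotic formula in the theory of numbers*, Proc. London Math. Soc. (3) 7 (1957).

[IK] H. Iwaniec and E. Kowalski, *Analytic Number Theory*, Amer. Math. Soc. Colloq. Publ. 53, 2004.

[KP] P. Koymans and C. Pagano, *On Stevenhagen's conjecture*, arXiv:2201.13424.

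[Ma] J. Maynard, *Small gaps between primes*, Ann. of Math. 181 (2015).

[Mc] O. McGrath, *A variation of the prime $k$-tuples conjecture with applications to quantum limits*, arXiv:2008.11119.

[MR] B. Mazur and K. Rubin, *Ranks of twists of elliptic curves and Hilbert's tenth problem*, Invent. Math. 181 (2010).

[Po] D. H. J. Polymath, *Variants of the Selberg sieve, and bounded intervals containing many primes*, Res. Math. Sci. 1 (2014).

[SD] P. Swinnerton-Dyer, *Rational points on certain intersections of two quadrics*, in *Abelian Varieties* (Egloffstein, 1993), de Gruyter, 1995.

[Up] H. Uppal, *Integral points on affine surfaces fibered over $\mathbb A^1$*, arXiv:2307.06638.
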